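\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[No Lipschitz inertial manifold for damped driven NLS]{A global attractor of the damped driven Nonlinear Schr\"odinger Equation that lies on no finite dimensional Lipschitz manifold}
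\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 1D damped, driven, cubic nonlinear Schr\"odinger equation (NLS) need not have an inertial manifold. For every damping rate and every period there is a real analytic, time independent force whose global attractor lies on no finite dimensional Lipschitz manifold, invariant or not, and has no bi-Lipschitz embedding into any Euclidean space. In fact this attractor, although its fractal dimension is finite, contains almost similar copies of every finite subset of Hilbert space.
\end{abstract}
\maketitle

\section{Introduction}

The damped, driven, nonlinear Schr\"odinger equation (NLS), \eqref{NLS}, models the envelope of a dispersive wave that is pumped from outside and absorbed by the medium, as happens in nonlinear optics and in plasmas (see e.g. \cite{BD}). The absorption acts equally on all wavelengths. Nevertheless the equation has a global attractor $\cA$ of finite fractal dimension \cite{Gh}, \cite{Wang}, made of smooth or analytic functions when the force is smooth or analytic \cite{Goubet}, \cite{OT}.

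One would like to describe the motion on $\cA$ by finitely many ordinary differential equations. The classical device is an \emph{inertial manifold} \cite{FST}: a finite dimensional, positively invariant Lipschitz manifold that contains $\cA$ and attracts all solutions exponentially. Jolly, Sadigov and Titi \cite{JST} record its existence for the NLS as an open problem. As a substitute they construct a \emph{determining form}, an ordinary differential equation in an infinite dimensional space of trajectories. It rests on the fact that a solution on $\cA$ is a Lipschitz function of the entire trajectory of its low Fourier modes. A single state in $\cA$ can be recovered from finitely many numbers in a H\"older continuous way \cite{HK}. Here we show that, in general, it cannot be recovered in a Lipschitz way. This settles the inertial manifold problem for the NLS in the negative.

The failure of the spectral gap condition does not decide such a question. For instance, inertial manifolds have recently been constructed for the Navier--Stokes equations on the sphere \cite{IKX}. The closest negative result is due to Mora and Sol\`a-Morales \cite{MS}, who found weakly damped wave equations whose attractors lie on no finite dimensional invariant $C^1$ manifold. Their obstruction is an orbit that spirals into a steady state with infinitely many frequencies. We also use such an orbit, but a spiral is bi-Lipschitz equivalent to a segment, so by itself it says nothing about Lipschitz manifolds. Lipschitz counterexamples were given by Eden, Kalantarov and Zelik \cite{EKZ} for abstract parabolic equations, and by Kostianko and Zelik \cite{KZ} for reaction-diffusion-advection systems. We take from \cite{EKZ} the idea of violating a doubling property. In both of these works the nonlinearity is designed so that two trajectories approach each other faster than exponentially. That cannot happen for the NLS, whose flow is Lipschitz backward in time. Moreover our nonlinearity is fixed, and only the force can be chosen.

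Our mechanism is the following. We construct a steady state that has both an incoming spiral and a small homoclinic loop. Copies of the spiral travel many times around the loop. Apart from a uniform contraction, each round acts on them by a fixed symplectic operator $B$, and each pause near the steady state rotates the normal modes. Since the lengths of the pauses are almost in geometric progression, the rotations can be prescribed independently. For a generic force with such a loop, the products of $B$ and the rotations approximate every symplectic map of finitely many modes. These maps deform the spiral into any finite configuration.

Three further ideas are adapted from other settings. The loop comes from realizing a prescribed ordinary differential equation inside the NLS, in the spirit of Pol\'a\v{c}ik \cite{Pol}. The use of nonresonant rotations and one coupling operator comes from quantum control \cite{CMSB}. Genericity with respect to the force alone is proved by a H\"ormander bracket argument in which $x$ plays the role of time and the force is a rough control; compare the deterministic Norris lemma of Hairer and Pillai \cite{HP}.

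Notation and the standard facts that we use are collected in section 2, and the results are stated in section 3. Section 4 contains linear estimates. The spiral and the loop are constructed in section 5, and $B$ is studied in section 6. Section 7 proves the generic properties. The proofs of the main results are completed in section 8.

\section{Preliminaries}

We study
\begin{equation}\label{NLS}
iu_t+u_{xx}+|u|^2u+i\gamma u=f,\qquad u(t,x+L)=u(t,x),
\end{equation}
where $\gamma>0$ and $f\in L^2$ does not depend on time. All function spaces are periodic, and $\|\cdot\|_s$ is the norm of $H^s$. The phase space is $H^2$, and estimates are meant in $H^2$ unless another space is named. The only property of the global attractor $\cA$ that we need is that it contains every solution which is bounded as $t\to-\infty$.

Until section 8.3 we take $L=2\pi$. We identify $\mathbb C$ with $\R^2$, write $J$ for multiplication by $i$, and put
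\[
\langle y,z\rangle=\int_0^{2\pi}y\cdot z\,dx,\qquad \Omega(y,z)=\langle Jy,z\rangle .
\]
When eigenvectors are needed we complexify, with a new imaginary unit unrelated to $J$, and extend all forms multilinearly.

Any $\phi\in H^2$ is a steady state for the force $f=\phi_{xx}+|\phi|^2\phi+\gamma J\phi$, and we use $\phi$ as the parameter. For $v=u-\phi$ the equation becomes
\begin{equation}\label{veq}
v_t+\gamma v=J\big(v_{xx}+\nabla V(v)\big)=Av+J\nabla K(v),\qquad A=J(\partial_x^2+S),
\end{equation}
where
\[
V(v)=\tfrac12Sv\cdot v+K(v),\quad S=|\phi|^2\,\mathrm{Id}+2\phi\otimes\phi,\quad K(v)=(\phi\cdot v)|v|^2+\tfrac14|v|^4 .
\]
We add a subscript $\phi$ when necessary. The operator $A$ has compact resolvent, and its spectrum is symmetric about both axes. If $M(t,x)$ is a symmetric matrix and
\[
y_t+cy=J(y_{xx}+My+g),\qquad z_t-cz=J(z_{xx}+Mz+\tilde g),
\]
then
\begin{equation}\label{green}
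\frac{d}{dt}\Omega(z,y)=\langle z,g\rangle-\langle \tilde g,y\rangle .
\end{equation}
We use the following standard facts.

\smallskip
\noindent(F1) \emph{Invariant manifolds} (\cite{Henry}, \cite{CHT}). Gaps in the spectrum of the linearized time-one map at a steady state give local unstable, stable and strong stable manifolds, by a contraction in a space of exponentially decaying functions on a half-line. As \eqref{veq} is polynomial in $(v,\phi)$, the half-orbits on these manifolds depend analytically, in the weighted norm, on the initial point and on $\phi$. On a finite dimensional unstable manifold the flow is that of a smooth ordinary differential equation. Hence an orbit from such a manifold to a (strong) stable one is smooth in $t$, and its time derivatives decay at the same rates and depend continuously on $\phi$. By \eqref{veq} these bounds also hold in $H^4$.

\smallskip
\noindent(F2) \emph{Center manifold and foliation} (\cite{VI}, \cite{CHT}). Suppose that $A$ has a spectral splitting
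\begin{equation}\label{split}
H^2=E^+\oplus E^c\oplus E^-,\qquad \dim E^\pm=2,
\end{equation}
with projections $\Pi^+,\Pi^c,\Pi^-$, where $e^{tA}$ is bounded on $E^c$ and the spectrum on $E^\pm$ is close enough to $\pm\gamma$. Cut off the nonlinearity outside a small ball. Then there is an invariant surface $\cM$ tangent to $E^+$, of class $C^4$ jointly with the parameters, which contains all small complete orbits. Through each $p\in\cM$ passes a leaf, which is a graph over $E^c\oplus E^-$ with Lipschitz constant at most $1$, depending continuously on $p$. The flow maps leaves into leaves, and on a leaf it contracts distances by a factor $Ce^{-3\gamma t/4}$. The leaf through $0$ is the strong stable manifold $W^{ss}$.

\smallskip
\noindent(F3) \emph{Dichotomies} (\cite[\S7.6]{Henry}). Suppose that the coefficients of a linear equation converge, as $t\to+\infty$ or as $t\to-\infty$, to those of an autonomous equation whose time-one map has a spectral gap. Then it has the corresponding exponential dichotomy on that half-line.

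\smallskip
\noindent(F4) \emph{Unique continuation.} If $z\in C^1(\R,H^2)$ solves $z_t+cz=J(z_{xx}+Mz)$ with $M$ bounded, and vanishes on an open rectangle, then $z\equiv0$. Indeed, after cutting the circle at a point of the rectangle, $z$ has zero Dirichlet and Neumann data, and the Carleman estimate of \cite{BP} applies.

\section{The Statements Of The Main Results}

\begin{theorem}\label{main}
For every $L>0$ and $\gamma>0$ there are a real analytic force $f$, a steady state $u^*$ of \eqref{NLS} and an infinite dimensional real subspace $\mathcal E\subset H^2$ with the following property. For all $a_1,\dots,a_N\in\mathcal E$ and $\eps>0$ there are $r>0$ and points $u_0,u_1,\dots,u_N\in\cA$, within distance $\eps$ of $u^*$, such that
\begin{equation}\label{copies}
\|u_j-u_0-ra_j\|_2\le\eps r,\qquad j=1,\dots,N .
\end{equation}
\end{theorem}

A metric space is \emph{doubling}, or has finite Assouad dimension, if every ball is covered by a bounded number of balls of half the radius.

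\begin{corollary}\label{cor}
Let $f$ be as in Theorem \ref{main}. Give $\cA$ the metric of $L^2$, $H^1$, $H^2$, or of any other norm that is continuous on $H^2$. Then we have the following.
\begin{enumerate}
\item No neighborhood of $u^*$ in $\cA$ is doubling. Thus no map from $\cA$ into any $\R^n$, linear or not, is bi-Lipschitz.
\item No finite dimensional Lipschitz manifold contains $\cA$. In particular \eqref{NLS} has no inertial manifold, however it is modified away from $\cA$.
\item Let $P_m$ be the projection onto the Fourier modes $|k|\le m$. There are no finite $m,T,C$ such that all differences $\delta$ of trajectories in $\cA$ satisfy
\[
\|\delta(0)\|_0\le C\sup_{|t|\le T}\big(\|P_m\delta(t)\|_0+\|P_m\delta_t(t)\|_0\big).
\]
\end{enumerate}
\end{corollary}

\begin{remark}
For large $m$ the inequality in (3) holds with $T=\infty$, by \cite[\S5]{JST}. So the unbounded time interval in the determining form cannot be shortened. Some restriction on $f$ is necessary, since $\cA$ is a point when $f$ is small. Our forces are generic among those with a certain homoclinic loop. We do not claim that they fill an open set.
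\end{remark}

Theorem \ref{main} combines the existence results in Propositions \ref{base} and \ref{loop}, the genericity result in Proposition \ref{generic}, and Lemmas \ref{words} and \ref{group}.

\section{A Priori Estimates}

\subsection{Elliptic subspaces}
The group $e^{tA}$ preserves the energy
\[
Q(z)=\Omega(Az,z)=\|z_x\|_0^2-\langle Sz,z\rangle .
\]
We call a spectral subspace $E^c$ of finite codimension \emph{elliptic} if it is a finite sum of spectral subspaces, on each of which $Q$ or $-Q$ is equivalent to $\|\cdot\|_1^2$. This property persists, with uniform constants, under perturbations of $S$ that are small as operators from $H^1$ to $H^{-1}$, because the Riesz projections of finite rank vary continuously.

On each summand $A$ is invertible, and skew-adjoint for $\pm Q$. Hence $E^c$ is a sum of $\Omega$-orthogonal planes $E_k$, with coordinates $\zeta_k=\xi_k+i\eta_k$ and frequencies $0<\omega_1\le\omega_2\le\cdots\to\infty$, such that
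\begin{equation}\label{coords}
\Omega=\sum d\xi_k\wedge d\eta_k,\qquad e^{tA}:\zeta_k\mapsto e^{\mp i\omega_kt}\zeta_k,\qquad \|z\|_s^2\asymp\sum\omega_k^s|\zeta_k|^2 .
\end{equation}
The upper sign holds for all large $k$. The last relation holds for $s=1$ by definition. It extends to $0\le s\le4$ by interpolation, since $A:E^c_{s+2}\to E^c_s$ is an isomorphism for $-1\le s\le2$. Here $E^c_s$ is the corresponding subspace of $H^s$.

Let $\cU$ be the group of all rotations $\zeta_k\mapsto e^{i\theta_k}\zeta_k$. It is compact in the strong topology. Let $I\in\cU$ be the rotation with all $\theta_k=\pi/2$. Let $\cK$ be the Banach space of operators that are bounded from $H^s$ to $H^{s+1}$ for $s=0,1$. Then
\begin{equation}\label{IJ}
I\Pi^c-J\in\cK ,
\end{equation}
with a locally uniform bound. Indeed, for large $r_0$ the principal value integral $\frac1\pi\int_{|r|>r_0}(A-r)^{-1}dr$ equals $I\Pi^c$ modulo $\cK$, by \eqref{coords}. The same integral for $J\partial_x^2$ equals $J$ modulo $\cK$. By the resolvent identity, the integrands differ by $O(|r|^{-3/2})$ in $\cK$.

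\subsection{A normal form}
\begin{lemma}\label{nf}
Let $M\in H^2$ be a symmetric matrix, and let $\bar M$ be the mean of $\frac12\tr M$. There are $Z,Z'\in\cK$, depending linearly and boundedly on $M$, such that
\[
JM=\bar MJ+[J\partial_x^2,Z]+Z' .
\]
\end{lemma}
\begin{proof}
In the original complex notation, $JMz=i(az+b\bar z)$ with $a=\frac12\tr M$. To define $Z$, divide the Fourier matrix entries $\hat a_{j-k}$ with $|j|\ne|k|$ by $k^2-j^2$, and the entries $\hat b_{j+k}$ with $(j,k)\ne0$ by $-(j^2+k^2)$. The divisors have modulus at least $\max(|j|,|k|)$, and $\sum(1+|n|)(|\hat a_n|+|\hat b_n|)\le C\|M\|_2$. Thus $Z\in\cK$. The remaining entries are $\hat a_0=\bar M$, one entry $\hat b_0$, and the entries $\hat a_{2j}=O(j^{-2})$.
\end{proof}

Consequently, if $z_t=Az+JM(t)z$ with $M$ bounded, then
\begin{equation}\label{nfeq}
(z+Zz)_t=A(z+Zz)+\bar MJz+Z''z,\qquad \|Z''\|_{\cK}\le C(\|M\|_2+\|M_t\|_2),
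\end{equation}
where $Z''=Z'+Z_t+ZJM+[Z,JS]$. Take $S=0$ here. It follows that, when $M$ and $M_t$ are bounded, the propagators of $z_t=J(z_{xx}+Mz)$ over unit time are unitary operators plus uniformly bounded elements of $\cK$.

\subsection{Time derivative bound}
The next lemma is a weighted form of the reverse Poincar\'e inequality of \cite{JST}.

\begin{lemma}\label{reg}
Let $\varrho(t)=e^{a_\pm t}$ for $\pm t\ge0$, where $a_+a_->0$. Let $z_t=J(z_{xx}+Mz)+g$ on $\R$, with all $\partial_t^jM$ bounded. If $z$ and all $\partial_t^jg$ are $O(\varrho)$ in $H^2$, then all $\partial_t^jz$ are $O(\varrho)$ in $H^4$.
\end{lemma}
\begin{proof}
We have just seen that
\[
\|z(t\pm1)\|_2\le\|z(t)\|_2+C\|z(t)\|_1+C\sup_{|s-t|\le1}\|g(s)\|_2 .
\]
Choose the direction in which $\varrho$ increases, and interpolate $\|z\|_1$. This gives
\[
\sup\varrho^{-1}\|z\|_2\le C\sup\varrho^{-1}(\|z\|_0+\|g\|_2).
\]
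Apply this to the difference quotients of $z$ in time, which are uniformly $O(\varrho)$ in $L^2$ by the equation. Thus $z_t=O(\varrho)$ in $H^2$, and we continue by induction. The equation then gives the bounds in $H^4$.
\end{proof}

Finally, assume \eqref{split} with $E^c$ elliptic, and let $0<c\le\gamma/2$. Suppose that $z_t=Az+g$, where $g=O(e^{-ct})$ and $z=O(e^{\gamma t/2})$ as $t\to+\infty$, together with their time derivatives. Duhamel's formula on the three summands, and the equation, give
\begin{equation}\label{asym}
z(t)=e^{tA}b+O(e^{-ct})\quad\text{in }H^4,\qquad b\in E^c_4 .
\end{equation}
This expansion may be differentiated in $t$. The same holds as $t\to-\infty$, with $|t|$ in the bounds.

\section{Two Connecting Orbits}

\begin{proposition}\label{base}
For every sufficiently small $\gamma>0$ there is an affine family of smooth functions $\phi_\mu$, $\mu\in\R^2$, such that the following hold for $\phi=\phi_0$.
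\begin{enumerate}
\item There is a splitting \eqref{split} with $E^c$ elliptic, and $A|_{E^\pm}$ is a Jordan block with eigenvalue $\pm\gamma$. The trace and determinant of $(A-\gamma)|_{E^+}$ are local coordinates near $\mu=0$. The quadratic part of \eqref{veq}, evaluated at a null vector of $A-\gamma$, is not in the range of $A-\gamma$.
\item Equation \eqref{veq} has a hyperbolic steady state $q$ whose unstable manifold $W^u(q)$ has dimension three and meets $W^{ss}$ transversally along an orbit $h$.
\item There are a compact interval $\cI$ and $d>0$ such that, for $x\in\cI$, evaluation at $x$ is injective on $E^+$. Moreover, for $x\in\cI$ the first components satisfy $q_1(x)>d$, and the equation $h_1(t,x)=d$ has exactly one root $t$, which is simple.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a degenerate linear operator.} For the constant matrix $S=\diag(9,4)$, the eigenvalues of $A$ satisfy $\lambda^2=-(k^2-9)(k^2-4)$, $k\in\mathbb Z$. The generalized kernel has dimension $8$, and the kernel is spanned by
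\[
\psi_1^\infty=(\cos3x,0),\ \ \psi_2^\infty=(\sin3x,0),\ \ \psi_3^\infty=(0,\cos2x),\ \ \psi_4^\infty=(0,\sin2x).
\]
If $A\tilde\psi_k^\infty=\psi_k^\infty$, then $\Omega(\psi_j^\infty,\tilde\psi_k^\infty)=\frac\pi5\mathsf g_{jk}$, where $\mathsf g=\diag(1,1,-1,-1)$. The energy is negative on the modes $|k|\le1$, where $4<|\lambda|<7$. It is positive on the modes $|k|\ge4$, where $|\lambda|>9$.

We approximate this matrix by one of the form $S_\phi$. Take $0\le\chi\in C_c^\infty(0,\pi)$ with $\int\chi^2=2\pi$, signs $\sigma_j,\sigma_j'$, and
\[
\phi_*=\sum_{j=0}^{n-1}\Big(\sigma_j\sqrt a\,\chi(nx-2\pi j),\ \sigma_j'\sqrt b\,\chi(nx-2\pi j-\pi)\Big).
\]
The components have disjoint supports. So $S_*=S_{\phi_*}$ is diagonal, has period $2\pi/n$, does not depend on the signs, and has mean $\diag(3a+b,a+3b)$. As $n\to\infty$, the top eigenvalue of $\partial_x^2+(S_*)_{11}$ on the modes $3+n\mathbb Z$ tends to $3a+b-9$, locally uniformly in $(a,b)$. That of $\partial_x^2+(S_*)_{22}$ on the modes $2+n\mathbb Z$ tends to $a+3b-4$. By Brouwer's theorem both vanish for suitable $(a,b)\to(\frac{23}8,\frac38)$.

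We obtain real null vectors $\psi_j\to\psi_j^\infty$ of $A_*=A_{\phi_*}$, with convergence in $H^1$. They satisfy $\Omega(\psi_j,\psi_k)=0$, because $\pm3\not\equiv\pm2\pmod n$. Hence the equations $A_*\tilde\psi_k=\psi_k$ are solvable. After a change of basis tending to the identity, $\Omega(\psi_j,\tilde\psi_k)=\frac\pi5\mathsf g_{jk}$. Since $S_*\to\diag(9,4)$ as operators from $H^1$ to $H^{-1}$, these eight vectors span a spectral subspace whose spectral complement $E_*$ is elliptic.

\emph{Step 2: the cubic and quadratic terms.} For $v=\sum X_j\psi_j^\infty$, consider the cubic form $\frac4\pi\int(\mathsf m\cdot v)|v|^2dx$. When $\mathsf m$ is $(\cos3x,0)$, $(\cos9x,0)$, $(\cos7x+\cos x,0)$ or $(0,\cos6x)$, it equals, respectively,
\[
X_1(3X_1^2+3X_2^2+2X_3^2+2X_4^2),\ \ X_1^3-3X_1X_2^2,\ \ 2X_1(X_3^2-X_4^2),\ \ X_3^3-3X_3X_4^2 .
\]
The combination $\mathsf m$ with coefficients $\frac3{32},\frac5{96},-\frac5{32},\frac13$ therefore gives
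\[
\mathsf c(X)=\tfrac13X_1^3+\tfrac18X_1(X_2^2-X_3^2)+\tfrac12X_1X_4^2+\tfrac13X_3^3-X_3X_4^2 .
\]
Choose the signs so that $\phi_*$ converges weakly to a small positive multiple of this $\mathsf m$. Then for some constant $\kappa_0>0$,
\[
\mathsf c_n(X):=\frac{5\kappa_0}\pi\int\Big(\phi_*\cdot\sum X_j\psi_j\Big)\Big|\sum X_j\psi_j\Big|^2dx\longrightarrow\mathsf c(X).
\]

Next let $S'$ be the derivative of $S_\phi$ at $\phi_*$ in a direction $\varphi$. If $\varphi=M(x)\phi_*$ with $M$ a smooth matrix, then $S'$ converges weakly to
\[
2\tr(MD)\,\mathrm{Id}+2(MD+DM^T),\qquad D=\diag(\tfrac{23}8,\tfrac38),
\]
which is an arbitrary smooth symmetric matrix. The ten symmetric products of the $\psi_j^\infty$ are linearly independent. So for large $n$ every symmetric $4\times4$ matrix has the form $\langle S'\psi_j,\psi_k\rangle$ with $\varphi$ smooth.

\emph{Step 3: scaling.} Let $\phi=\phi_*+\gamma^2\varphi$, $\tau=\gamma t$, and
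\[
v=\kappa_0\gamma^2\Big(\sum X_j\psi_j+\gamma\sum P_j\tilde\psi_j+\gamma^{1/2}Y\Big),\qquad Y\in E_* .
\]
Project \eqref{veq} on the three components; the equation for $P$ is found by applying $\Omega(\psi_j,\cdot)$. We get
\begin{equation}\label{scaled}
\begin{aligned}
X'+X&=P+O(\gamma^{1/2}),\\
P'+P&=X+\mathsf NX+\mathsf g^{-1}\nabla\mathsf c_n(X)+O(\gamma^{1/2}),\\
Y'+Y&=\gamma^{-1}A_*Y+O(\gamma^{1/2}).
\end{aligned}
\end{equation}
For fixed $n$ the errors are polynomials in $(X,P,Y,\varphi)$ whose coefficients have the stated size. By Step 2, $\mathsf g\mathsf N$ can be any symmetric matrix. We choose $\varphi$, affine in $\mu$, so that
\[
\mathsf N=\diag(-2,\mathsf N_\mu,-5),\qquad \mathsf N_\mu=\begin{pmatrix}1+\mu_1&-1\\1&-1+\mu_2\end{pmatrix}.
\]

\emph{Step 4: the model.} Consider $X''+2X'=\mathsf NX+\mathsf g^{-1}\nabla\mathsf c(X)$ with $\mu=0$. The eigenvalues at the origin are $-1\pm i$, $-1\pm2i$, and the Jordan pairs $0$ and $-2$. For small $\mu$ the block near $0$ is $\sqrt{1+\mathsf N_\mu}-1$, whose trace and determinant are local coordinates in $\mu$. The right and left null vectors of $\mathsf N_0$ are $(1,1)$ and $(1,-1)$. At $X=(0,1,1,0)$ the second and third components of $\mathsf g^{-1}\nabla\mathsf c$ are $(0,-1)$. This gives the condition on the quadratic part in (1).

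The $X_1$-axis is invariant and carries the equation $X_1''+2X_1'+2X_1-X_1^2=0$. Its energy decreases, so one separatrix of the saddle $X_1=2$ stays in $(-1,2)$ and tends to $0$. This orbit takes each value close to $2$ exactly once, and transversally. The eigenvalues at $(2,0,0,0)$ solve $\lambda^2+2\lambda=2,\frac12,\frac12,-7$. So this point is hyperbolic, with three unstable directions.

Transversality means that the only solutions of the variational equation that decay at $-\infty$ and are $O(e^{-3\tau/4})$ at $+\infty$ are the multiples of the derivative of the orbit. The variational equation decouples. The $X_1$-part gives just these multiples, and the $X_4$-part has no nonzero solution decaying at $-\infty$. In a Jordan basis the remaining part is triangular, with diagonal entries $y''+2y'=\frac14X_1y$. If $y\ne0$ decays at $-\infty$, then $\rho=y'/y$ is positive at first and solves $\rho'=\frac14X_1-2\rho-\rho^2$. It cannot cross $-\frac12$, so $y$ is not $O(e^{-3\tau/4})$. This proves transversality.

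\emph{Step 5: persistence.} Fix $n$ so large that the conclusions of Step 4 persist with $\mathsf c_n$ in place of $\mathsf c$. Give $E_*$ an equivalent norm for which $e^{tA_*}$ is an isometry. On bounded sets, the time-one map of \eqref{scaled} is then $O(\gamma^{1/2})$ close in $C^3$, jointly with $\mu$, to the product of the time-one map of the model and $e^{-1}$ times a linear isometry. The estimates behind (F1) are uniform with respect to this isometry.

So for small $\gamma$ the implicit function theorem gives a value $\mu=o(1)$ with a double zero eigenvalue. We take it as the new origin. The remaining conditions on this block, the hyperbolic point and the transversal connection all persist. The eigenvalues of $A$ near $\pm i\gamma$ and $\pm2i\gamma$ are simple, hence imaginary by symmetry, and $Q$ is definite on the two corresponding planes. These planes and the continuation of $E_*$ form the elliptic subspace $E^c$. This proves (1) and (2).

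Along $h$ we have $Y=O(\gamma^{1/2})$. Differentiating the last equation of \eqref{scaled} shows that also $Y'=O(\gamma^{1/2})$. Thus $h_1/(\kappa_0\gamma^2)$ and its $\tau$-derivative are uniformly close to $X_1(\tau)\cos3x$ and its derivative. Also $E^+$ is close to the span of $\psi_2^\infty,\psi_3^\infty$. So (3) holds on a short interval around $\pi/12$.
\end{proof}

From now on $\gamma$ is fixed. For $\phi$ near $\phi_0$ in $H^2$, the splitting, the ellipticity, (F2), (2) and (3) persist with uniform constants. The orbit $h$ depends analytically on $\phi$, among functions that are bounded and $O(e^{-3\gamma t/4})$. By \eqref{asym},
\begin{equation}\label{b}
e^{\gamma t}h(t)=e^{tA}b+O(e^{-\gamma t/2})\quad\text{as }t\to+\infty,\qquad b\in E^c_4 .
\end{equation}
This is the spiral. A dot will denote the derivative with respect to $\phi$ in a direction $\dot\phi$.

\begin{proposition}\label{loop}
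For every $\eps_0>0$ there are $\alpha\in(0,\gamma/4)$ and an analytic hypersurface $\cH\subset H^2$, within distance $\eps_0$ of $\phi_0$, with the following properties. For $\phi\in\cH$ the eigenvalues of $(A-\gamma)|_{E^+}$ are $\lambda_u>\alpha$ and $-\lambda_s<-\alpha$. Equation \eqref{veq} has a nonzero solution $\ell=O(e^{-\alpha|t|})$, analytic in $\phi$, with
\begin{equation}\label{small}
\sup_t\|\ell\|_2+\int_\R(\|\ell\|_2+\|\ell_t\|_2)\,dt<\eps_0 .
\end{equation}
There is a nonzero bounded solution $w_0$ of $w_t-\gamma w=J(w_{xx}+D^2V(\ell)w)$, and
\begin{equation}\label{tangent}
T_\phi\cH=\Big\{\dot\phi:\int_\R\langle w_0,\nabla\dot V(\ell)\rangle\,dt=0\Big\}.
\end{equation}
\end{proposition}
\begin{proof}
We use the Bogdanov--Takens scaling \cite[\S7.3]{GH}. By (1), the flow on $\cM$ for $\phi=\phi_\mu$ can be written as
\[
s_{tt}=\beta_1s+\beta_2s_t-s^2+O\big(|ss_t|+s_t^2+|s|^3+|\beta|s^2\big),
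\]
where $\beta$ is a local coordinate for $\mu$. Put $\beta=(\kappa^2,\kappa\tilde\beta)$ and $s=\kappa^2\tilde s(\kappa t)$. Then $\tilde s''=\tilde s-\tilde s^2+\tilde\beta\tilde s'+O(\kappa)$. For $\kappa=\tilde\beta=0$ this has the homoclinic orbit $\frac32\operatorname{sech}^2(\cdot/2)$. The derivative of its splitting in $\tilde\beta$ is proportional to $\int(\tilde s')^2\ne0$. So for small $\kappa$ there is a loop at some $\tilde\beta=O(\kappa)$, and $\|\ell\|_2+\|\ell_t\|_2\le C\kappa^2e^{-\kappa|t|/2}$. Fix $\kappa$ so small that \eqref{small} holds, and let $\alpha=\kappa/2$.

The origin is now hyperbolic for \eqref{veq}. Its unstable manifold is a curve, and its stable manifold is a hypersurface transversal to $\cM$. Their splitting is an analytic function of $\phi\in H^2$, with nonzero derivative in $\tilde\beta$. Let $\cH$ be a small piece of its zero set. The solution $w_0$ is the one that is $\Omega$-orthogonal to the stable manifold, and \eqref{tangent} is Melnikov's formula, which follows from \eqref{green}.
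\end{proof}

We fix $\eps_0$ small, depending only on $\phi_0$ and $\gamma$. In particular $|\ell|<d/2$ and $\ell$ lies on $\cM$. By (3), for $x\in\cI$ the curve $t\mapsto\ell(t,x)$ is an injective immersion into $\R^2\setminus\{0\}$, tending to $0$ at both ends.

\section{The Scattering Operator}

Let $\phi\in\cH$ and $R(t)=JD^2K(\ell(t))$. After removing the factor $e^{-\gamma t}$, the linearization along the loop is
\begin{equation}\label{lin}
z_t=Az+R(t)z .
\end{equation}
The operator
\[
\cG g(t)=\int_{-\infty}^te^{(t-s)A}(1-\Pi^+)g(s)\,ds-\int_t^\infty e^{(t-s)A}\Pi^+g(s)\,ds
\]
maps $L^1(\R,H^j)$ to bounded functions, for $j=0,1,2$. By \eqref{small}, $R\cG$ has norm less than $\frac12$ on these spaces. So for $a\in E^c$ the equation $z_a=e^{tA}a+\cG Rz_a$ defines a bounded solution of \eqref{lin}. It is asymptotic to $e^{tA}a$ at $-\infty$ and to $e^{tA}Ba$ at $+\infty$, with errors $O(e^{-\alpha|t|})$, where
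\[
Ba=a+\int_\R e^{-tA}\Pi^cRz_a\,dt .
\]
The operator $B$ is close to the identity on $E^c_j$, hence invertible. It preserves $\Omega$ by \eqref{green}.

Let $\cS$ be the closure, in the strong operator topology of $E^c=E^c_2$, of the set of products
\begin{equation}\label{word}
U_nBU_{n-1}B\cdots U_1BU_0,\qquad n\ge1,\quad U_j\in\cU .
\end{equation}
It is a semigroup, because multiplication is separately continuous.

\begin{lemma}\label{inverse}
The semigroup $\cS$ contains $\cU$ and $B^{-1}$.
\end{lemma}
\begin{proof}
Apply \eqref{nfeq} with $M=D^2K(\ell)$, and put $y=\Pi^c(z_a+Zz_a)$. By \eqref{IJ} and \eqref{small},
\[
y_t=(A+\bar MI)y+\tilde Zz_a,\qquad\int_\R\|\tilde Z\|_{\cK}\,dt\le C\eps_0 .
\]
Hence $B=e^{\theta I}(1+D)$, where $\theta=\int\bar M\,dt$ and $\|D\|_{\cK}\le C\eps_0$.

Fix $c>0$, independent of $\phi$, with $c\le\omega_1^{1/2}$. Let $U$ rotate $E_k$ by the angle $\frac\pi2-c\omega_k^{-1/2}$, and put $B_1=U(1+D)\in\cU B$. By \eqref{coords}, the form $\Omega(z,Uz)$ is equivalent to $\|z\|_0^2$. Also $U+U^{-1}$ acts on $E_k$ as $2\sin(c\omega_k^{-1/2})$, so it is an isomorphism from $E_j^c$ to $E^c_{j+1}$ for $j=0,1$. Since $\eps_0$ is small, both statements remain true for $B_1$.

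Thus $B_1$ is orthogonal on $E_0^c$ for the quadratic form $\Omega(z,B_1z)$, and $B_1+B_1^{-1}$ is compact, self-adjoint and injective. Its eigenspaces are finite dimensional and invariant under $B_1$. Therefore $B_1^{n_l}\to1$ strongly on $E^c_0$ for some $n_l\to\infty$. The isomorphism $(B_1+B_1^{-1})^2:E^c_0\to E^c_2$ commutes with $B_1$, so the convergence also holds on $E_2^c$. Hence $1$ and $B_1^{-1}$ belong to $\cS$.
\end{proof}

\section{Generic Forces}

\begin{proposition}\label{generic}
There is a real analytic $\phi\in\cH$ such that
\begin{enumerate}
\item the numbers $\lambda_u,\lambda_s,\omega_1,\omega_2,\dots$ are algebraically independent over $\mathbb Q$;
\item $\Omega(\psi,b)\ne0$ for every complex eigenvector $\psi$ of $A|_{E^c}$;
\item $\Omega(\psi',B\psi)\ne0$ for all complex eigenvectors $\psi,\psi'$ of $A|_{E^c}$.
\end{enumerate}
\end{proposition}

We do not estimate these quantities. They are analytic in $\phi$, so it is enough to show that none of them vanishes on an open set. We test this at parameters of very low regularity.

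\subsection{Rough parameters}
Call $\phi\in W^{2,\infty}$ \emph{rough} if $\phi_{xx}$ has one-sided limits everywhere and has, in every interval, a nonzero jump parallel to $(1,0)$ and one parallel to $(0,1)$. Rough functions are dense in $H^2$. We may assume that $\cH$ is a graph over an open subset of a hyperplane, in the direction of a trigonometric polynomial. So rough functions are dense in $\cH$ as well.

\begin{lemma}\label{rough}
Let $\phi$ be rough, and let $P(x,\xi)$ be a polynomial in $\xi\in\R^2$ with $C^2$ coefficients on an interval. If $P(x,\phi(x))\equiv0$, then all the coefficients vanish.
\end{lemma}
\begin{proof}
Differentiating twice shows that $\nabla_\xi P(x,\phi)\cdot\phi_{xx}$ agrees almost everywhere with a continuous function. So each component of $\nabla_\xi P(x,\phi(x))$ vanishes on a dense set, hence everywhere. By induction all derivatives of $P(x,\cdot)$ vanish at $\phi(x)$.
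\end{proof}

The lemma applies to coefficients in $H^3\subset C^2$. The solutions below lie in $H^4$, so they and their first $x$-derivatives may serve as coefficients.

\begin{lemma}\label{parallel}
Let $\phi\in\cH$ be rough, let $v$ be $\ell$ or $h$, and let $z\in C^\infty(\R,H^4)$ solve $z_t+cz=J(z_{xx}+D^2V(v)z)$. If $v_t\ne0$ and $z\cdot Jv_t=0$ on an open rectangle, then $z\equiv Ce^{(\gamma-c)t}v_t$ for a constant $C$.
\end{lemma}
\begin{proof}
Put $y=v_t$ and write $z=\theta y$ on the rectangle. The equations for $y$ and $z$ give
\[
(\theta_t+(c-\gamma)\theta)y=J(2\theta_xy_x+\theta_{xx}y).
\]
Fix $t$. The scalar product with $Jy$ shows that $\theta_{xx}\in H^3_{loc}$. The scalar product with $y$ shows that $\theta_x\,Jy\cdot y_x\in H^4_{loc}$. Differentiating, we find $\theta_x\,Jy\cdot y_{xx}\in H^3_{loc}$. Now insert $y_{xx}=-D^2V(v)y-J(y_t+\gamma y)$. We obtain a polynomial identity in $\phi$, with coefficients in $H^3_{loc}$, whose quadratic part is $2\theta_x(\phi\cdot y)(\phi\cdot Jy)$. By Lemma \ref{rough}, $\theta_x=0$. Hence $\theta=Ce^{(\gamma-c)t}$, and (F4) completes the proof.
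\end{proof}

\subsection{The bracket argument}
Let $z^\pm$ solve \eqref{lin}, and let $w,\tilde w$ solve
\begin{align}
w_t-\gamma w&=J(w_{xx}+D^2V(\ell)w+g),\qquad g=D^2(\nabla V)(\ell)[z^+,z^-],\label{w}\\
\tilde w_t-\gamma\tilde w&=J(\tilde w_{xx}+D^2V(h)\tilde w).\label{wt}
\end{align}
We assume that $z^\pm$ and $w$ are bounded, and that $\tilde w$ is $O(e^{\gamma t})$ at $+\infty$ and exponentially small at $-\infty$. These bounds are to hold in $H^4$ and for all time derivatives. Any of the four functions may be zero. For smooth $F:\R^2\to\R$ with $F(v)=O(|v|^3)$ at $0$, define
\begin{equation}\label{Lambda}
\Lambda_F(x)=\int_\R\Big(D^2F(\ell)[z^+,z^-]+\nabla F(\ell)\cdot w+\nabla F(h)\cdot\tilde w\Big)\,dt .
\end{equation}
The integral converges absolutely in $H^4$. Put $F_j(v)=v_j|v|^2$, so that $\dot K=\dot\phi_1F_1+\dot\phi_2F_2$.

\begin{lemma}\label{key}
Let $\phi\in\cH$ be rough. Suppose that a symmetric matrix $\Gamma\in H^4$ satisfies
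\begin{equation}\label{annih}
\int_0^{2\pi}\big(\tr(\Gamma\dot S)+\dot\phi_1\Lambda_{F_1}+\dot\phi_2\Lambda_{F_2}\big)\,dx=0\quad\text{for all }\dot\phi\in T_\phi\cH .
\end{equation}
Then $\tilde w=0$, and $z^+=0$ or $z^-=0$. If $z^+=z^-=w=0$, then also $\Gamma=0$.
\end{lemma}
\begin{proof}
By \eqref{tangent} there is a Lagrange multiplier $c_0$ with the following property. If we add $c_0w_0$ to $w$, and the symmetric part of $c_0\int w_0\otimes\ell\,dt$ to $\Gamma$, then \eqref{annih} holds for all $\dot\phi\in H^2$. The new $w$ has the required bounds, by Lemma \ref{reg} applied to $e^{-\gamma t}w_0$. We now have
\[
\tr(\Gamma\,\partial S/\partial\phi_j)+\Lambda_{F_j}=0,\qquad j=1,2 .
\]
The first term is linear in $\phi$. Lemma \ref{rough} gives $\Lambda_{F_j}=0$ and $(\tr\Gamma)\mathrm{Id}+2\Gamma=0$. So the new $\Gamma$ vanishes.

Let $\mathcal N$ be the space of polynomials $F=O(|v|^3)$ with $\Lambda_F\equiv0$. The first two terms in \eqref{Lambda} are the coefficient of $ab$ in $F(\mathbf v)$, where $\mathbf v=\ell+az^++bz^-+abw$. By the equations, and modulo $a^2$ and $b^2$, the function $\mathbf v_{xx}+\nabla V(\mathbf v)$ is a constant coefficient combination of $\ell,z^\pm,w$ and their time derivatives. Likewise $h_{xx}+\nabla V(h)=-J(h_t+\gamma h)$. Differentiating \eqref{Lambda} twice, we obtain
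\[
\Lambda_F''(x)=-\Lambda_{\nabla F\cdot\nabla V_\xi}(x)\big|_{\xi=\phi(x)}+r_F(x).
\]
Here $r_F$ is the time integral of a polynomial in $\ell,h,z^\pm,w,\tilde w$ and their first derivatives. Each of its monomials contains a factor $\ell$, or $\tilde w$ and two factors $h$, possibly differentiated. Hence $r_F\in H^3$. Now
\[
V_\xi=\tfrac14|v|^4+\xi_1F_1+\xi_2F_2+\tfrac12|\xi|^2|v|^2+(\xi\cdot v)^2 .
\]
So Lemma \ref{rough} shows that $\mathcal N$ is invariant under $F\mapsto\nabla F\cdot\nabla G$ for
\[
G=v_1^2,\quad v_2^2,\quad v_1v_2,\quad F_1 .
\]
The first two operators show that $\mathcal N$ is spanned by monomials. The third connects all the monomials of a given degree, and the fourth raises the degree by one. Since $F_1\in\mathcal N$, the space $\mathcal N$ contains every polynomial that is $O(|v|^3)$. By approximation in $C^3$ on a large disc,
\[
\Lambda_F\equiv0\quad\text{for all }F\in C_c^\infty(\R^2\setminus\{0\}).
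\]

Let $x\in\cI$. Near its crossing with the line $v_1=d$, the curve $h(\cdot,x)$ is a regular arc that is met neither by the rest of this curve nor by $\ell(\cdot,x)$. Near this arc use the coordinates $(t,n)$, where $n$ is the signed normal distance. Let $\chi$ be a test function, and cut off in $n$. The choice $F=\chi(t)n$ shows that $\tilde w=\theta h_t$ on the arc. The choice $F=\chi(t)$ then shows that $\theta_t=0$. This holds on an open set of $(t,x)$, while Lemma \ref{parallel} gives $\theta=Ce^{2\gamma t}$. Hence $C=0$ and $\tilde w=0$.

Next use such coordinates near an arc of $\ell(\cdot,x)$. The choice $F=\chi(t)n^2$ gives $(z^+\cdot J\ell_t)(z^-\cdot J\ell_t)=0$ on $\R\times\cI$. One factor vanishes on a rectangle, so one of $z^\pm$ equals $Ce^{\gamma t}\ell_t$. This is bounded only if $C=0$, because $\lambda_s<\gamma$.

Finally, if $z^\pm$ and the original $w$ vanish, the argument used for $\tilde w$ applies to $c_0w_0$ along $\ell$. It gives $c_0=0$, so the original $\Gamma$ vanishes.
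\end{proof}

\subsection{The eigenvalues}
Consider $A=J(\partial_x^2+S)$ for all symmetric $S$ in a ball of $H^2$ that contains the matrices $S_\phi$, $\phi\in\cH$. For large $n$, the circle $|\lambda|=n^2+n$ avoids the spectrum and encloses $2n+1$ pairs of eigenvalues $\pm\lambda$. Let $\Pi_n$ be the Riesz projection, and put $p_j(S)=\tr(A^{2j}\Pi_n)$.

\begin{lemma}\label{eig}
If $P$ is a nonzero polynomial, then $\Psi=P(p_1,\dots,p_{2n+1})$, evaluated at $S_\phi$, vanishes on no open subset of $\cH$.
\end{lemma}
\begin{proof}
First, $\Psi$ is not identically zero on the ball. Take $S=a(x)\mathrm{Id}$, where $a\ge0$ is a small multiple of a narrow bump. By first order perturbation theory, the top $2n+1$ eigenvalues $\sigma_k$ of $\partial_x^2+a$ are simple and nonzero. Their gradients with respect to $a$ are the squares of the eigenfunctions. These squares are linearly independent, since outside the bump they contain distinct exponentials $e^{\pm2\sqrt{\sigma_k}x}$. So $(\sigma_k)$ fills an open set as $a$ varies. As $p_j=2\sum_k(-\sigma_k^2)^j$, the claim follows.

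We have $\dot p_j=2j\tr(A^{2j-1}\Pi_nJ\dot S)$, and the kernel of $\Pi_n$ is a finite sum of products of $H^4$ functions, locally analytic in $S$. Hence $\dot\Psi=\int\tr(\Gamma\dot S)\,dx$, with $\Gamma\in H^4$ analytic in $S$. The same is then true for every iterated directional derivative of $\Psi$.

Suppose that $\Psi(S_\phi)=0$ on an open subset of $\cH$. Lemma \ref{key}, with all four functions zero, gives $\Gamma=0$ at the rough points of this subset, hence on all of it. So every first derivative of $\Psi$ vanishes there, and by induction every derivative does. By analyticity $\Psi\equiv0$, a contradiction.
\end{proof}

\subsection{The spiral and the scattering coefficients}
Let $\lambda,\lambda'$ be simple eigenvalues of $A|_{E^c}$ on an open set $\mathcal O\subset\cH$, with eigenvectors $\psi,\psi'$ analytic in $\phi$. Put $z^-=z_\psi$ and $z^+=z_{B^{-1}\psi'}$. By \eqref{green}, for every $T$,
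\begin{align}
\Omega(\psi,b)&=e^{(\gamma+\lambda)T}\Omega(\psi,h(T))+\int_T^\infty e^{(\gamma+\lambda)t}\langle\psi,\nabla K(h)\rangle\,dt,\label{bT}\\
\Omega(\psi',B\psi)&=e^{\lambda'T}\Omega(\psi',z^-(T))+\int_T^\infty e^{\lambda't}\Omega(\psi',Rz^-)\,dt .\label{BT}
\end{align}
On functions that are $O(e^{\alpha t/2})$ on $\R$, the operator $\cG=(\partial_t-A)^{-1}$ is analytic in $\phi$. On this space $1-\cG R$ is invertible, because $1-R\cG$ is invertible on $L^1$. So
\[
z^--e^{\lambda t}\psi=(1-\cG R)^{-1}\cG Re^{\lambda t}\psi
\]
is analytic in $\phi$ with values in this space. Therefore \eqref{bT} and \eqref{BT} are analytic on $\mathcal O$. Moreover the integrals in them, and their derivatives in $\phi$, tend to zero exponentially as $T\to\infty$.

\begin{lemma}\label{nonzero}
Neither $\Omega(\psi,b)$ nor $\Omega(\psi',B\psi)$ vanishes identically on $\mathcal O$.
\end{lemma}
\begin{proof}
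We work at a rough $\phi\in\mathcal O$, with $\dot\phi\in T_\phi\cH$. We will use the following observation. If $a\in E^c_4$ and $\Omega(\psi,a)=0$, then $a$ has no component along the simple eigenvalue $-\lambda$. Consequently
\begin{equation}\label{prim}
e^{t(A+\lambda)}a\ \text{ has a bounded primitive in }H^4 .
\end{equation}

\emph{The spiral.} Suppose that $\Omega(\psi,b)\equiv0$. By (F3), equation \eqref{wt} has a solution
\[
\tilde w=e^{(\gamma+\lambda)t}\psi+O(e^{\gamma t/2}),\qquad t\to+\infty .
\]
We may add to it any element of the two dimensional space of solutions that are $O(e^{\gamma t/2})$. By \eqref{green}, that space is the $\Omega$-annihilator of $TW^{ss}$. Also
\[
\Omega(\tilde w,h_t)=\Omega(\psi,(A-\gamma)b)=0 .
\]
By transversality we can therefore choose $\tilde w$ to annihilate $TW^u(q)$. It then decays exponentially at $-\infty$, by (F3). Apply Lemma \ref{reg} to $e^{-\gamma t}\tilde w-\chi(t)e^{\lambda t}\psi$, where $\chi$ is a smooth step from $0$ to $1$. This gives the bounds required in section 7.2.

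By \eqref{green},
\begin{equation}\label{id1}
\int_{-\infty}^T\langle\tilde w,\dot Sh+\nabla\dot K(h)\rangle\,dt=\Omega(\tilde w,\dot h)(T).
\end{equation}
Differentiating \eqref{bT} in $\phi$, we see that the right side equals $-\Omega(\dot\psi,e^{T(A+\lambda)}b)+o(1)$. By \eqref{prim}, its Ces\`aro means in $T$ tend to zero. By \eqref{b} and \eqref{prim}, $\int_{-\infty}^T\tilde w\otimes h\,dt$ is bounded in $H^4$. Let $\Gamma$ be the symmetric part of a weak limit point of its Ces\`aro means. Then \eqref{id1} gives \eqref{annih}, with $z^\pm$ and $w$ replaced by zero. Lemma \ref{key} yields $\tilde w=0$, which is false.

\emph{The scattering coefficient.} Suppose that $\Omega(\psi',B\psi)\equiv0$. Then also $\Omega(z^+,z^-)=\Omega(B^{-1}\psi',\psi)=0$. Apply Lemma \ref{reg} to $z^--e^{\lambda t}\psi$ and $z^+-e^{\lambda't}\psi'$, with the weights $e^{\alpha t/2}$ and $e^{-\alpha t/2}$, and then use \eqref{asym}. It follows that $z^\pm$ and their time derivatives are bounded in $H^4$, and that their asymptotics hold in $H^4$. With $g$ as in \eqref{w}, formula \eqref{green} gives
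\begin{equation}\label{id2}
\int_{-T}^T\Big(\langle z^+,(\dot S+D^2\dot K(\ell))z^-\rangle+\langle g,\dot\ell\rangle\Big)dt=\Big[\Omega(z^+,\dot z^-)\Big]_{-T}^T .
\end{equation}
Differentiating \eqref{BT}, we see that the boundary value at $T$ is $-\Omega(\dot\psi',e^{T(A+\lambda')}B\psi)+o(1)$. As $t\to-\infty$ we have $\dot z^-=e^{\lambda t}\dot\psi+t\dot\lambda z^-+o(1)$. So the boundary value at $-T$ is $\Omega(e^{-T(A+\lambda)}B^{-1}\psi',\dot\psi)+o(1)$. By \eqref{prim} the Ces\`aro means of both tend to zero, and $\int_{-T}^Tz^+\otimes z^-dt$ is bounded in $H^4$.

It remains to treat the term with $\dot\ell$. By \eqref{green},
\[
\int_\R\langle g,\ell_t\rangle\,dt=\Big[\Omega(z^+,z_t^-)\Big]_{-\infty}^\infty=-(\lambda+\lambda')\,\Omega(z^+,z^-)=0 .
\]
By (F3), equation \eqref{w} has bounded solutions on each half-line. Those bounded at $-\infty$ fill the hyperplane $\Omega(w,\ell_t)(0)=-\int_{-\infty}^0\langle g,\ell_t\rangle\,dt$. Those bounded at $+\infty$ satisfy $\Omega(w,\ell_t)(0)=\int_0^\infty\langle g,\ell_t\rangle\,dt$, so they lie in this hyperplane. Thus there is a solution $w$ bounded on $\R$. Lemma \ref{reg}, applied to $e^{-\gamma t}w$, bounds its derivatives. Once more by \eqref{green},
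\[
\int_\R\langle g,\dot\ell\rangle\,dt=\int_\R\langle w,\dot S\ell+\nabla\dot K(\ell)\rangle\,dt .
\]
Taking Ces\`aro means in \eqref{id2} as before, we obtain \eqref{annih} with $\tilde w=0$. Lemma \ref{key} yields $z^+=0$ or $z^-=0$, which is false.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
Let $\mathcal B$ be the Banach space with norm $\sum e^{k^2}|\hat\phi_k|$. It consists of real analytic functions and is dense in $H^2$. As $\cH$ is a graph in the direction of a trigonometric polynomial, $\cH\cap\mathcal B$ is a nonempty hypersurface in $\mathcal B$, and a Baire space. If an analytic function on $\cH$ vanishes on an open subset of $\cH\cap\mathcal B$, then its Taylor series there is zero by density. So it vanishes on an open subset of $\cH$.

By Lemma \ref{eig}, each condition $P(p_1,\dots,p_{2n+1})\ne0$ therefore defines an open dense subset of $\cH\cap\mathcal B$. Impose these conditions for all large $n$ and all nonzero $P$ with coefficients in $\mathbb Q(\gamma)$. Then the eigenvalues $\gamma+\lambda_u$, $\gamma-\lambda_s$, $i\omega_k$ are algebraically independent over $\mathbb Q(\gamma)$, which gives (1). In particular, taking for $P$ the discriminant, any finite number of the eigenvalues are simple on an open dense set. By Lemma \ref{nonzero}, each of the countably many conditions in (2) and (3) holds on an open dense set as well. Baire's theorem completes the proof.
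\end{proof}

\section{Proofs Of The Main Results}

We fix $\phi$ as in Proposition \ref{generic}.

\subsection{Following the loop}
\begin{lemma}\label{words}
Let $\tau_1,\dots,\tau_N$ be sufficiently large, and put $y_j=e^{\tau_j(A-\gamma)}b$. For every $G\in\cS$ and $\eps>0$ there are $v_1,\dots,v_N\in W^u(q)$, $p\in H^2$ and $r>0$ such that
\[
\|p\|_2+r<\eps,\qquad\|v_j-p-rGy_j\|_2\le\eps r .
\]
\end{lemma}
\begin{proof}
It suffices to treat a product $G$ of the form \eqref{word}.

\emph{Step 1: the passage times.} The flow on $\cM$ is $C^1$ linearizable near the saddle $0$ \cite{Hartman}. Take a transversal to the loop at $\ell(0)$, and put $\nu=\lambda_s/\lambda_u$. On one side of the loop, the point at distance $\rho$ from $\ell(0)$ returns after the time $\lambda_u^{-1}\log(1/\rho)+c+o(1)$, at distance $c'\rho^\nu(1+o(1))$, where $c'>0$.

Let $p(t)$ be the orbit on $\cM$ that crosses the transversal at a time $T_1$ at distance $e^{-\lambda_u\theta}$. Let $T_2,\dots,T_{n+1}$ be its next crossing times. Then
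\[
T_{l+1}-T_l=\nu^{l-1}\theta+c_l+o(1)\quad\text{as }\theta\to\infty,\qquad l=1,\dots,n .
\]
By Proposition \ref{generic}(1), the numbers $\nu^{l-1}\omega_k$ are linearly independent over $\mathbb Q$. By Kronecker's theorem there is a sequence of pairs $(T_1,\theta)\to(\infty,\infty)$ along which, strongly on $E^c$,
\begin{equation}\label{kron}
e^{T_1A}\to U_0,\qquad e^{(T_{l+1}-T_l)A}\to U_l\ \ (1\le l<n),\qquad e^{(T-T_n)A}\to U_n,
\end{equation}
where $T=\frac12(T_n+T_{n+1})$. We take $\theta/T_1\to\infty$. All limits below are along this sequence. By the linearization,
\begin{equation}\label{pbound}
\|p(t)\|_2\le C\sum_{l=1}^{n+1}e^{-\alpha|t-T_l|}\quad\text{on }[0,T_{n+1}],
\end{equation}
and $p(T_l+\cdot)\to\ell$ locally uniformly. In particular $p(0)\to0$ and $p(T)\to0$.

\emph{Step 2: points on the same leaf.} By Proposition \ref{base}(2), $W^u(q)$ contains a two dimensional disc that crosses the leaf $W^{ss}$ transversally at $h(\tau_j)$. By Brouwer degree, the leaf through $p(0)$ meets this disc at a point $v_j(0)\to h(\tau_j)$. Let $v_j(t)$ be its orbit. Up to time $T_{n+1}$, both $p$ and $v_j$ stay in the ball where the equation was not modified. Fix $j$ and put $z=e^{\gamma t}(v_j-p)$. Then
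\[
z_t=Az+\tilde Rz,\qquad\tilde R=J\int_0^1D^2K\big(p+s(v_j-p)\big)ds,\qquad\|\tilde R\|\le C\big(\|p\|_2+e^{-3\gamma t/4}\big).
\]
The two orbits lie on a common leaf, so $\|\Pi^+z\|_2\le\|(1-\Pi^+)z\|_2$. Gronwall's lemma for $(1-\Pi^+)z$, with \eqref{pbound}, shows that $z$ is bounded on $[0,T_{n+1}]$, uniformly along the sequence.

\emph{Step 3: passing to the limit.} Put $T_0=0$, and cut $[0,T]$ at the midpoints of the intervals $[T_l,T_{l+1}]$. On the first piece, $\tilde Rz-e^{\gamma t}J\nabla K(h(\tau_j+t))\to0$ in $L^1$. By Duhamel's formula and \eqref{b},
\[
e^{-T_1A/2}\,\Pi^cz(T_1/2)\to y_j .
\]
On the piece that contains $T_l$, shift time by $T_l$, so that it becomes $[-t_-,t_+]$ with $t_\pm\to\infty$. Let $a=e^{t_-A}\Pi^cz(-t_-)$. Let $g=\tilde Rz$ on this piece, and $g=0$ elsewhere. Since $z$ is bounded, on this piece
\[
z=e^{tA}a+\cG g+O\big(e^{-\gamma(t+t_-)/2}+e^{-\gamma(t_+-t)/2}\big).
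\]
Also $\tilde R-R\to0$ in $L^1(-t_-,t_+)$. Hence $(1-R\cG)(g-Rz_a)\to0$ in $L^1(\R)$. Therefore $g-Rz_a\to0$, and
\[
e^{-t_+A}\Pi^cz(t_+)=a+\int_\R e^{-tA}\Pi^cg\,dt=Ba+o(1).
\]
Combining the pieces and using \eqref{kron}, we find $\Pi^cz(T)\to Gy_j$. Finally $\Pi^\pm z(T)\to0$, since $z$ is bounded on $[0,T_{n+1}]$ and $\tilde R(T+\cdot)\to0$ locally uniformly. The points $v_j(T)$ and $p(T)$, with $r=e^{-\gamma T}$, have the required properties.
\end{proof}

\subsection{Generating the symplectic group}
\begin{lemma}\label{group}
For every $N$, the semigroup $\cS$ contains all linear symplectic maps of $E_1\oplus\dots\oplus E_N$, extended by the identity on the other planes.
\end{lemma}
\begin{proof}
Let $\mathfrak g$ be the set of bounded operators $X$ on $E^c$ such that $e^{tX}\in\cS$ for all real $t$. By the product formulas for sums and commutators, $\mathfrak g$ is a norm closed Lie algebra. By Lemma \ref{inverse}, it is invariant under conjugation by $\cU$ and $B$. We identify $X\in\mathfrak g$ with the quadratic form $\Omega(z,Xz)$.

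The rotation of $E_k$ shows that $|\zeta_k|^2\in\mathfrak g$. Hence $\mathfrak g$ contains
\[
|\zeta_1(Bz)|^2=\Big|\sum_k\Theta_k\Big|^2,\qquad\Theta_k=c_k\zeta_k+c_k'\bar\zeta_k ,
\]
where $c_kc_k'\ne0$ by Proposition \ref{generic}(3). The corresponding operator has finite rank, so its conjugates depend norm continuously on $U\in\cU$. We may therefore integrate them over $\cU$ against real continuous weights.

The weights $\cos2\theta_k$ and $\sin2\theta_k$ give the real and imaginary parts of $c_k\overline{c_k'}\zeta_k^2$. So $\mathfrak g$ contains all quadratic forms on $E_k$. For $k>1$, the weight $\cos\theta_1\cos\theta_k$ gives $\operatorname{Re}(\Theta_1\overline{\Theta_k})$. This is a nonzero bilinear form on $E_1\times E_k$, since $\Theta_1$ is close to $\zeta_1$ and $\Theta_k\ne0$. The algebra $\mathfrak{sl}(E_1)\oplus\mathfrak{sl}(E_k)$ acts irreducibly on such forms, so $\mathfrak g$ contains all of them. Their brackets give the bilinear forms on every $E_j\times E_k$. Thus $\mathfrak g\supset\mathfrak{sp}(2N,\R)$, and the group $Sp(2N,\R)$ is connected.
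\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
First let $L=2\pi$, and let $\gamma$ be small. Take $u^*=\phi$, so that $f$ is real analytic and $\phi+W^u(q)\subset\cA$. Let $e_k\in E_k$ be the vector with $\zeta_k=1$, and let $\mathcal E$ be the linear span of the $e_k$.

Add the zero vector to the given list $(a_j)$. By adding further vectors, we may assume that the list has $N$ entries, all in the span of $e_1,\dots,e_N$. Let $\mathsf A$ be an invertible matrix whose columns are the coordinates of vectors $\tilde a_j$ with $\|\tilde a_j-a_j\|_2<\eps/8$.

By Proposition \ref{generic}(2), there is $U\in\cU$ with $b_k:=\zeta_k(Ub)>0$ for all $k$. Then
\[
\xi_k\big(Ue^{\tau(A-\gamma)}b\big)=b_ke^{-\gamma\tau}\cos\omega_k\tau .
\]
These functions of $\tau$ are linearly independent on every half-line. Choose large $\tau_1,\dots,\tau_N$ so that the matrix $\Xi=(\xi_k(Uy_j))_{k,j\le N}$ is invertible. For $\kappa\ge1$ the map
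\[
G_\kappa:(\xi,\eta)\mapsto\big(\kappa\,\mathsf A\Xi^{-1}\xi,\ \kappa^{-1}(\mathsf A\Xi^{-1})^{-T}\eta\big)
\]
of the first $N$ planes is symplectic. By Lemma \ref{group}, $G_\kappa U\in\cS$, and $G_\kappa Uy_j=\kappa\tilde a_j+O(1)$. Fix a large $\kappa$, and apply Lemma \ref{words} with a sufficiently small tolerance. We obtain points $v_j\in W^u(q)$ of norm less than $\eps$, a point $p$ and $r>0$ such that
\[
\|v_j-p-\kappa ra_j\|_2\le\tfrac12\eps\kappa r .
\]
Put $u_j=\phi+v_j$, and let $u_0$ be the point that corresponds to the zero vector. This gives \eqref{copies}, with $\kappa r$ in place of $r$.

For general $L$ and $\gamma$, take $\sigma=2\pi n/L$, with the integer $n$ so large that the result holds for period $2\pi$ and damping $\gamma/\sigma^2$. The map $u\mapsto\sigma u(\sigma^2t,\sigma x)$ sends the bounded complete solutions of that problem to bounded complete solutions of \eqref{NLS} with period $L$, damping $\gamma$ and force $\sigma^3f(\sigma x)$. On the phase space it is linear, bounded and injective. The theorem follows.
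\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In the given norm, Riesz's lemma provides any number $N$ of unit vectors in $\mathcal E$ at mutual distances at least $\frac12$. By \eqref{copies}, every neighborhood of $u^*$ in $\cA$ contains, for some $r$, a set of $N$ points whose mutual distances lie between $r/4$ and $3r$. So it is not doubling. Subsets of $\R^n$ are doubling, and this property is preserved by bi-Lipschitz maps. This proves (1). It also proves (2), since a finite dimensional Lipschitz manifold has a bi-Lipschitz chart around each of its points.

For (3), let $z(t)$ solve the linearization of \eqref{NLS} at $u^*$, with $z(0)=a$. By the Arzel\`a--Ascoli theorem, the map $a\mapsto P_mz$ is compact from $L^2$ to $C^1([-T,T],P_mL^2)$. So there is $a\in\mathcal E$ with $\|a\|_0=1$ whose image is as small as we wish. Apply \eqref{copies} to this $a$, and let $\delta$ be the difference of the trajectories through $u_1$ and $u_0$. The flow is continuously differentiable in $H^2$, so $\delta/r\to z$ uniformly on $[-T,T]$ as $\eps\to0$. By the equation, also $P_m\delta_t/r\to P_mz_t$. Hence the inequality in (3) fails for every $C$.
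\end{proof}

\end{document}
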